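\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\g}{\mathfrak g}
\newcommand{\ip}{\mathbin{\lrcorner}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\title{Type-I Blowup Solutions for Yang--Mills Flow\\ with Prescribed Singularity Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every nonflat shrinking Yang--Mills soliton whose curvature tends to zero at infinity, and every product of such a soliton with a Euclidean space, is the tangent flow of a Type-I singularity on every bundle over every closed Riemannian manifold of the same dimension and with the same structure group. No symmetry or spectral condition is assumed. The singular points, their models, and a degenerate profile along the Euclidean factor can be prescribed, and the initial data form a family of finite codimension. As a corollary, the Type-I tangent flows on any closed five-manifold are exactly the nonflat solitons with bounded curvature.
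\end{abstract}

\section{Introduction}

\subsection{Background for the Yang--Mills flow}
Let $G\subseteq SO(N_0)$ be a compact Lie group with Lie algebra $\g$, and let $P$ be a principal $G$-bundle over a Riemannian manifold $(M,g)$ of dimension $n$. Locally a connection is a $\g$-valued 1-form $A$, with curvature $F_{ij}=\partial_iA_j-\partial_jA_i+[A_i,A_j]$. The Yang--Mills flow is
\begin{equation}\label{eq:YM}
\partial_tA=-D_A^*F_A .
\end{equation}
On closed manifolds it exists for all time when $n\le4$ \cite{Rad92,Str94,Wal19}. For $n\ge5$ it can blow up \cite{Nai94,Gro01,Gas02,WZ21}. We always put the singular time at $t=0$. The singularity is of \emph{Type I} if $(-t)|F_A|$ is bounded.

A \emph{soliton} is a smooth $\g$-valued 1-form $V$ on $\RR^m$ such that
\begin{equation}\label{eq:soliton}
D_V^*F_V+\tfrac12\,y\ip F_V=0,\qquad y\ip V=0 .
\end{equation}
The second condition only fixes the gauge. Then $\bV(x,t)=(-t)^{-1/2}V(x/\sqrt{-t})$ solves \eqref{eq:YM} for $t<0$. We call $V$ \emph{conical} if $|F_V(y)|\to0$ as $|y|\to\infty$. Its pullback to $\RR^m\times\RR^k$ is again a soliton, denoted by $V\times\RR^k$.

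Weinkove \cite[Main Theorem]{Wei04} proved that at a Type-I singular point on a closed manifold, every sequence of parabolic blowups subconverges smoothly, modulo gauge, to a nonflat soliton with bounded curvature. Such a limit is called a \emph{tangent flow}. He also gave explicit conical $SO(n)$-equivariant solitons on $\RR^n$ for $5\le n\le9$.

These examples are stable under equivariant perturbations \cite{DS19,GS20}. Without symmetry, Kim and Lee \cite{KL24} constructed a family of flows on $\RR^n$ that converge to them modulo gauge. The family is parametrized by the part of a small, decaying perturbation that lies in the positive spectrum of the linearized operator. For $n=5$, Greilhuber and Wallauch \cite{GW26} have since shown that the nonpositive spectrum consists only of the six modes given by translations in space and time. All of these works treat one explicit soliton in each dimension $5\le n\le 9$, on flat space. We study the converse of Weinkove's theorem: which solitons occur as tangent flows, and on which manifolds?

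\subsection{Prescribed singularities of geometric flows and main theorem}
For the Ricci flow, Stolarski \cite{Sto22} realized each asymptotically conical shrinker on some closed manifold. For the mean curvature flow the corresponding result is due to Lee and Zhao \cite{LZ24}. Chen, Lee, Sun and Zhao \cite{CLSZ26} extended it to products with Euclidean factors and to Riemannian ambient spaces. Our main theorem is a Yang--Mills counterpart of these results. It also prescribes the solution in a full space-time neighbourhood of each singular point.

Call a smooth function $T$, defined near $0\in\RR^k$, \emph{admissible} if
\[
c|z|^q\le T(z)\le C|z|^4\qquad\text{for some } c,C,q>0 .
\]
Examples are $|z|^4$ and $z_1^2z_2^2+|z|^6$. For $k=0$ we put $T=0$. Let $I(V)$ be the number of nonpositive eigenvalues, with multiplicity, of the operator $-L$ associated with $V$ in Section \ref{sec:spectral}.

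\begin{theorem}\label{thm:main}
Let $(M^n,g)$ be a closed manifold or Euclidean space, let $P\to M$ be a principal $G$-bundle, and let $A_*$ be a smooth connection (with all derivatives bounded if $M=\RR^n$). Let $p_1,\dots,p_J\in M$ be distinct. At each $p_\ell$ choose a trivialization of $P$, normal coordinates $X=(x,z)\in\RR^{m_\ell}\times\RR^{k_\ell}$, a nonflat conical soliton $V_\ell$ on $\RR^{m_\ell}$, and an admissible function $T_\ell(z)$.

Then there is $\delta>0$ with the following property. For every $\eta_0>0$ and all sufficiently small $t_0>0$, there is a smooth solution $A$ of \eqref{eq:YM} on $M\times[-t_0,0)$ such that:
\begin{enumerate}[label=(\alph*)]
\item $A$ is of Type I. It is singular at $p_1,\dots,p_J$ and extends smoothly to $t=0$ elsewhere.
\item After a constant change of the trivialization at $p_\ell$,
\[
\sqrt{-t}\,A(\sqrt{-t}\,y,t)=(V_\ell\times\RR^{k_\ell})(y)+O((-t)^{\delta/2})\quad\text{in }C^\infty_{\rm loc}(\RR^n).
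\]
\item In a fixed neighbourhood of $(p_\ell,0)$,
\[
|F_A|(x,z,t)=|F_{\bV_\ell}|\big(x,t-T_\ell(z)\big)+O\big((|x|^2+T_\ell(z)-t)^{-1+\delta/2}\big).
\]
\item There are a finite-dimensional space $Z$ of smooth $\operatorname{ad}P$-valued 1-forms and a Lipschitz map $\zeta$ from a $C^2$-neighbourhood of $0$ to $Z$, with $\zeta(0)=0$, such that for every smooth $v$ in this neighbourhood $A(-t_0)+v+\zeta(v)$ is the initial value of a flow satisfying (a)--(c). If all $k_\ell=0$, then $\dim Z\le\sum_\ell I(V_\ell)$.
\item $A(-t_0)=A_*$ outside the balls $B_{\eta_0}(p_\ell)$, and $\|A(-t_0)-A_*\|_{W^{1,2}}<\eta_0$.
\end{enumerate}
\end{theorem}

Part (b) involves no time-dependent gauge transformation. Restricting $v$ in (d) to a closed complement of $Z$ gives a Lipschitz graph of codimension $\dim Z$. On $\RR^n$ we also obtain a statement in the form used in \cite{KL24}.

\begin{theorem}\label{thm:euclid}
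Let $W$ be any nonflat conical soliton on $\RR^n$. Let $\lambda>0$ be smaller than the first positive eigenvalue of $-L$. For every smooth $v$ with $\|v\|_{C^2(\RR^n)}$ small enough, there is a smooth solution $A$ of \eqref{eq:YM} on $\RR^n\times[-1,0)$ with
\[
\Pi_{>0}\big(A(-1)-W-v\big)=0
\]
that satisfies (a) and (b) at the origin. Moreover, for a smooth family $S(t)$ of gauge transformations,
\[
|S^*A-\bW|(X,t)\le C\|v\|_{C^2}\min\{1,|X|+\sqrt{-t}\}^{2\lambda-1}.
\]
\end{theorem}

Even for Weinkove's soliton this strengthens \cite[Theorem 1.1 and Section 4]{KL24}. There $v$ must decay almost like $|X|^{-1}$, and the relative error in $L^\infty$ is $(-t)^\delta$ with $\delta<1/200$. Here $v$ need not decay, and the exponent is $\min\{\lambda,1/2\}$.

\begin{corollary}\label{cor:converse}
\begin{enumerate}[label=(\alph*)]
\item On any $G$-bundle over any closed Riemannian five-manifold, the tangent flows of Type-I singularities are exactly the nonflat solitons on $\RR^5$ with bounded curvature.
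\item For given $n$ and $G$, the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item A Type-I singularity occurs on some $G$-bundle over some closed $n$-manifold.
\item There is a nonflat $\g$-valued soliton on $\RR^n$ with bounded curvature.
\item For every $G$-bundle over every closed Riemannian $n$-manifold and every nonempty finite set of points, the smooth connections whose flow has Type-I blowup exactly on that set are dense in $W^{1,2}$.
\end{enumerate}
They hold for all $n\ge5$ if $\g$ contains a copy of $\mathfrak{so}(5)$.
\end{enumerate}
\end{corollary}

For $n\ge6$ we do not know whether \emph{every} nonflat soliton with bounded curvature occurs. When some $k_\ell>0$, the codimension in Theorem \ref{thm:main}(d) is not claimed to be optimal.

\subsection{Comments on the method of proof}
The soliton $V\times\RR^k$ is singular along a whole plane. To isolate the singularity we postpone the blowup at $z$ by the time $T(z)$, and start from $\bV(x,t-T(z))$. This idea comes from the semilinear heat equation. With $T=bz^2$ it is the reconnecting profile of Merle, Rapha\"el and Szeftel \cite{MRS17}, who correct it to high order under symmetry and a nonresonance condition on the spectrum. Degenerate profiles appear in \cite{BK94,AV97,MZ22}.

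The soliton $V$ may have unstable modes that grow much faster than time translation, so we need an approximate solution of very high order. For admissible $T$, each step of the expansion gains a fixed power of the local scale, while resonances cost only logarithms. This is why no spectral hypothesis is needed.

To correct the approximate solution we use the de-Turck gauge \cite{Str94}. As in \cite{KL24}, which follows \cite{CCMS24}, we combine Gaussian $L^2$ theory with Kato's inequality and barriers. Our barrier has two scales and absorbs the full Type-I curvature term, even where the flow is far from the soliton. It fails only on a bounded region in similarity variables. We add a damping term there and remove it with the spectral theory of the soliton. This splitting is in the spirit of inner--outer gluing \cite{dPMW17}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} sets up the gauge-fixed equation and collects facts about solitons. Section \ref{sec:approx} constructs approximate solutions. Section \ref{sec:estimates} contains the linear and nonlinear estimates, and Section \ref{sec:main} proves the results stated above. The local parabolic estimates that we use are recalled in Appendix \ref{app}.

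\section{Preliminaries}\label{sec:prelim}
We use Frobenius norms, with $|F|^2=\sum_{i,j}|F_{ij}|^2$, and write $\jy=(1+|y|^2)^{1/2}$. The symbol $\partial^\beta$ denotes a coordinate derivative in space and time, and $|\beta|$ counts time derivatives twice.

\subsection{Formulation of the de-Turck flow}
For a time-dependent connection $A$ and a section $a$ of $\operatorname{ad}P$, put
\[
\mc R(A,a)=\partial_tA-D_Aa+D_A^*F_A .
\]
Suppose that $\mc R(B,b)=0$, and let $S$ solve $\partial_tS=Sb$ with $S(-t_0)=1$. Then
\begin{equation}\label{eq:gauge}
A=SBS^{-1}-dS\,S^{-1}
\end{equation}
satisfies $\partial_tA=S(\partial_tB-D_Bb)S^{-1}$. Hence $A$ solves \eqref{eq:YM}, and $A(-t_0)=B(-t_0)$.

Let $\nabla$ be the covariant derivative given by $A$ and $g$, and let $\Delta_A=\nabla^i\nabla_i$. Expanding the curvature and commuting derivatives gives
\begin{equation}\label{eq:expand}
\mc R(A+u,\,a-D_A^*u)=\mc R(A,a)+\mc P_{A,a}u-\mc N_A(u),
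\end{equation}
where
\begin{align*}
\mc P_{A,a}u&=\partial_tu+[a,u]-\Delta_Au-\mc F_Au+\operatorname{Ric}(u),\qquad (\mc F_Au)_j=2[u^i,F_{ij}],\\
\mc N_A(u)_j&=2[u^i,\nabla_iu_j]-[u^i,\nabla_ju_i]+[u^i,[u_i,u_j]].
\end{align*}
The map $\mc F_A$ is symmetric with $|\mc F_Au|\le4|F_A||u|$, and $\langle[a,u],u\rangle=0$. So Kato's inequality gives, in the weak sense,
\begin{equation}\label{eq:kato}
\big(\partial_t-\Delta-4|F_A|-|\operatorname{Ric}|\big)|u|\le\big\langle\mc P_{A,a}u,\,u/|u|\big\rangle ,
\end{equation}
where $u/|u|$ is read as $0$ at zeros of $u$.

\subsection{Spectral properties of the linearized operator}\label{sec:spectral}
Let $W$ be a soliton on $\RR^n$ that is bounded together with all its derivatives. In the similarity variables $y=X/\sqrt{-t}$, $\tau=-\log(-t)$, $\tilde u=\sqrt{-t}\,u$, we have
\begin{equation}\label{eq:similarity}
\mc P_{\bW,0}u=(-t)^{-3/2}(\partial_\tau-L)\tilde u,\qquad L=\Delta_W-\tfrac12y\cdot\nabla-\tfrac12+\mc F_W .
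\end{equation}
Let $\|\cdot\|_\gamma$ be the norm of $L^2_\gamma=L^2(\gamma\,dy)$, where $\gamma=e^{-|y|^2/4}$. On this space $-L$ is the weighted connection Laplacian plus a bounded symmetric term, so it is self-adjoint and bounded below. The inequality $\||y|u\|_\gamma\le C(\|u\|_\gamma+\|\nabla u\|_\gamma)$ and Rellich's theorem show that its resolvent is compact. We write $\Pi_{>\lambda}$ and $\Pi_{<\lambda}$ for the spectral projectors of $-L$.

Put $\kappa=4\sup|F_W|$ and $L_0=\Delta-\frac12y\cdot\nabla$. Kato's inequality implies the domination of semigroups \cite{HSU77}
\begin{equation}\label{eq:domination}
|e^{\sigma L}u|\le e^{\kappa\sigma}e^{\sigma L_0}|u| .
\end{equation}
The operator $e^{\sigma L_0}$ has the Mehler kernel
\[
(4\pi(1-e^{-\sigma}))^{-n/2}\exp\Big(-\frac{|y'-e^{-\sigma/2}y|^2}{4(1-e^{-\sigma})}\Big).
\]
The following way of turning Gaussian bounds into pointwise bounds goes back to work of Herrero and Vel\'azquez; see \cite{Vel92}.

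\begin{lemma}\label{lem:growth}
Let $\lambda\in\RR$, $\nu>\max\{0,2(\lambda+\kappa)\}$ and $\tau_0\in[-\infty,\infty)$. Let $u$ be a mild $L^2_\gamma$ solution of $(\partial_\tau-L)u=h$ for $\tau\ge\tau_0$. Assume that
\[
\|u(\tau)\|_\gamma\le e^{-\lambda\tau},\qquad |h|\le e^{-\lambda\tau}\jy^\nu,
\]
and, if $\tau_0$ is finite, that $|u(\tau_0)|\le e^{-\lambda\tau_0}\jy^\nu$. Then $|u|\le Ce^{-\lambda\tau}\jy^\nu$, with $C$ independent of $\tau_0$.
\end{lemma}

\begin{proof}
Fix $(y,\tau)$ and let $\sigma_y=1+2\log\jy$. The Mehler formula gives
\[
(e^{\sigma L_0}\langle\cdot\rangle^\nu)(y)\le C\langle e^{-\sigma/2}y\rangle^\nu\le Ce^{-\nu\sigma/2}\jy^\nu\qquad(0\le\sigma\le\sigma_y).
\]
Since $\sigma_y\ge1$ and $e^{-\sigma_y/2}|y|\le1$, the Cauchy--Schwarz inequality also gives $|e^{\sigma_yL_0}f(y)|\le C\|f\|_\gamma$.

With $\sigma=\min\{\sigma_y,\tau-\tau_0\}$, write
\[
u(\tau)=e^{\sigma L}u(\tau-\sigma)+\int_0^\sigma e^{\sigma'L}h(\tau-\sigma')\,d\sigma' .
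\]
By \eqref{eq:domination}, the integral at $y$ is at most $Ce^{-\lambda\tau}\jy^\nu\int_0^\infty e^{(\kappa+\lambda-\nu/2)\sigma'}d\sigma'$. If $\sigma=\sigma_y$, the first term is at most $Ce^{-\lambda\tau}e^{(\kappa+\lambda)\sigma_y}\le Ce^{-\lambda\tau}\jy^\nu$. Otherwise it is at most $Ce^{(\kappa+\lambda-\nu/2)\sigma}e^{-\lambda\tau}\jy^\nu$, by the bound on $u(\tau_0)$.
\end{proof}

Apply the lemma to $e^{-\mu\tau}U$ with $\tau_0=-\infty$. It shows that if $U$ is in the domain of $L$ and $(L+\mu)U$ has polynomial growth, then $U$ has polynomial growth. It also shows that an eigenfunction $\xi$ of $-L$ with eigenvalue at most $\lambda$ satisfies $|\xi|\le C\jy^\nu$. Elliptic estimates on balls of radius $\jy^{-1}$, where the drift is bounded after rescaling, then give $|\partial^\beta\xi|\le C_\beta\jy^{\nu+|\beta|}$.

\begin{lemma}\label{lem:inner}
Let $\lambda$ not be an eigenvalue of $-L$, and let $\nu>\max\{0,2(\lambda+\kappa)\}$. Suppose that $|h|\le e^{-\lambda\tau}\jy^\nu$ for $\tau\ge\tau_0$ and that $|v|\le e^{-\lambda\tau_0}\jy^\nu$. Then $(\partial_\tau-L)u=h$ has a solution, depending linearly on $(v,h)$, such that
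\[
u(\tau_0)-v\in\operatorname{Ran}\Pi_{<\lambda},\qquad \|u(\tau_0)-v\|_\gamma\le Ce^{-\lambda\tau_0},\qquad |u|\le Ce^{-\lambda\tau}\jy^\nu .
\]
If $v=0$, then also $|\nabla u|\le Ce^{-\lambda\tau}\jy^{\nu+1}$. The constant is independent of $\tau_0$.
\end{lemma}

\begin{proof}
Define
\[
u(\tau)=e^{(\tau-\tau_0)L}\Pi_{>\lambda}v+\int_{\tau_0}^\tau e^{(\tau-\sigma)L}\Pi_{>\lambda}h(\sigma)\,d\sigma-\int_\tau^\infty e^{(\tau-\sigma)L}\Pi_{<\lambda}h(\sigma)\,d\sigma .
\]
The spectral gap at $\lambda$ gives $\|u(\tau)\|_\gamma\le Ce^{-\lambda\tau}$. Thus $u(\tau_0)-v$ is a combination of finitely many eigenfunctions with coefficients $O(e^{-\lambda\tau_0})$, and Lemma \ref{lem:growth} applies. The gradient bound is \eqref{eq:A1} on cylinders of radius $\jy^{-1}$.
\end{proof}

\subsection{Conical solitons}
Let $H=(\RR^m\times(-\infty,0])\setminus\{(0,0)\}$, with coordinates $(x,s)$. We use the local derivative estimates for \eqref{eq:YM} from \cite[Theorem 2.2]{Wei04}: a bound for $|F|$ on a parabolic cylinder gives bounds for every $|\nabla^jF|$ on a smaller cylinder with the same final time.

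\begin{lemma}\label{lem:conical}
If $V$ is a conical soliton on $\RR^m$, then $\bV$ extends smoothly to $H$. In particular, $|\partial^\beta V|\le C_\beta\jy^{-1-|\beta|}$.
\end{lemma}

\begin{proof}
The Bochner inequality $(\partial_t-\Delta)|F|\le C|F|^2$ shows that $f=|F_V|$ satisfies
\[
-\Delta f+\tfrac12y\cdot\nabla f+f\le Cf^2\quad\text{where }f>0 .
\]
Outside a large ball $Cf\le\frac14$, and $|y|^{-1}$ is a supersolution of $-\Delta+\frac12y\cdot\nabla+\frac34$. Since $f\to0$, the maximum principle gives $f\le C'|y|^{-1}$. Next,
\[
\big(-\Delta+\tfrac12y\cdot\nabla+1-CC'|y|^{-1}\big)\big(|y|^{-2}-|y|^{-5/2}\big)=\tfrac14|y|^{-5/2}+O(|y|^{-3}).
\]
A second comparison gives $f\le C\jy^{-2}$, that is, $|F_{\bV}|\le C(|x|^2-s)^{-1}$.

Hence all $\nabla^jF_{\bV}$ are bounded on $\{1\le|x|\le2\}\times[-1,0)$. A spatial derivative of order $j$ of $D^*F$ is a polynomial in covariant derivatives of $F$ and in derivatives of $\bV$ of order less than $j$. Integrating $\partial_s\bV=-D^*F$ in time therefore bounds all derivatives of $\bV$ on this set, by induction on $j$. The lemma follows by scaling.
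\end{proof}

The next lemma is a dimension reduction. Its integral identities are of the kind used in \cite{CM12} and, for Yang--Mills solitons, in \cite{CZ15,KS16}.

\begin{lemma}\label{lem:reduction}
Let $V$ be a nonflat soliton on $\RR^m$ with bounded curvature. Then $m\ge5$. If $V$ is not conical, there is a nonflat soliton on $\RR^{m-1}$ with bounded curvature.
\end{lemma}

\begin{proof}
All $\nabla^jF$ are bounded. Let $\Sigma_{ij}=\langle F_{il},F_{jl}\rangle-\frac14|F|^2\delta_{ij}$. The Bianchi identity and \eqref{eq:soliton} give $\partial_i\Sigma_{ij}=\frac12y^i\langle F_{il},F_{jl}\rangle$. Let $e$ be a unit vector, $\gamma_\sigma=e^{-|y-\sigma e|^2/4}$, and $Y$ an affine vector field. Integrating $\partial_i(\Sigma_{ij}Y^j\gamma_\sigma)$ gives
\[
\int\Big(\Sigma_{ij}\partial_iY^j+\frac\sigma2\langle e\ip F,Y\ip F\rangle+\frac18(y-\sigma e)\cdot Y\,|F|^2\Big)\gamma_\sigma=0 .
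\]
For $\sigma=0$ and $Y=y$ this reads $\int(1-\frac m4+\frac18|y|^2)|F|^2\gamma=0$, so $m\ge5$. For $Y=e$ it shows that $\Theta_e(\sigma)=\int|F|^2\gamma_\sigma$ satisfies
\[
\Theta_e'(\sigma)=-2\sigma\int|e\ip F|^2\gamma_\sigma .
\]
Suppose that $\Theta_e(\sigma)\downarrow0$ as $\sigma\to\infty$ for every $e$. By Dini's theorem the convergence is uniform in $e$. Since $|F|$ is Lipschitz, $V$ is conical.

Otherwise $\Theta_e$ has a positive limit for some $e$. As $\Theta_e'$ is integrable, there are $\sigma_i\to\infty$ with $\sigma_i^2\int|e\ip F|^2\gamma_{\sigma_i}\to0$. The translates $V(\cdot+\sigma_ie)$ satisfy $D^*F+\frac12y\ip F=-\frac12\sigma_i\,e\ip F$, and the right side tends to $0$ in $L^2_{\rm loc}$. In radial gauge they subconverge smoothly to a soliton $V'$ with bounded curvature and $e\ip F_{V'}=0$. It is nonflat by dominated convergence. In a gauge with $e\ip V'=0$, it is pulled back from $e^\perp$.
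\end{proof}

\section{Approximate solutions}\label{sec:approx}
We now take the data of Theorem \ref{thm:main}. If all $k_\ell=0$, put $q=2$. Otherwise let $q\ge4$ be an even integer with $T_\ell\ge c|z|^q$ near $0$ for all $\ell$. Put $\alpha=1/(2q)$. In the first two subsections we work at one point $p_\ell$ and drop the index.

\subsection{Homogeneous solutions of the linearized flow}
Let $\mc E=x\cdot\partial_x+2s\partial_s$. For $\omega\in\RR$, let $\mc H^\omega$ be the space of smooth vector-valued functions on $H$ that are annihilated by some power of $\mc E-\omega$. Equivalently, its elements are finite sums
\[
\sum_j(|x|^2-s)^{\omega/2}\big(\log(|x|^2-s)\big)^jU_j ,
\]
where the $U_j$ are smooth on $H$ and invariant under parabolic dilations. Degrees add under products, $\partial_x$ lowers the degree by $1$, and $\partial_s$ lowers it by $2$. By Lemma \ref{lem:conical}, $\bV\in\mc H^{-1}$.

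Consider the operator
\[
\mc D=\partial_s-\Delta_{\bV}-\mc F_{\bV}
\]
on $\g\otimes\RR^n$-valued functions of $(x,s)$. It is $\mc P_{\bW,0}$ for $W=V\times\RR^k$, restricted to forms independent of $z$. These forms make up a reducing subspace for $L$, so Section \ref{sec:spectral} applies to them.

\begin{lemma}\label{lem:onto}
For every $\omega\in\RR$, the map $\mc D:\mc H^\omega\to\mc H^{\omega-2}$ is onto. If $\xi$ is an eigenfunction of $-L$ with eigenvalue $\mu$ that is independent of $z$, then $(-s)^{\mu-1/2}\xi(x/\sqrt{-s})$ belongs to $\mc H^{2\mu-1}$.
\end{lemma}

\begin{proof}
Let $h\in\mc H^{\omega-2}$ and $\mu=(\omega+1)/2$. In similarity variables $(-s)^{3/2}h=e^{-\mu\tau}\sum_j\tau^jh_j(y)$, where the $h_j$ are smooth with polynomial growth. We solve
\[
\big(\partial_\tau-(L+\mu)\big)\sum_j\tau^jU_j=\sum_j\tau^jh_j
\]
among polynomials in $\tau$ with coefficients in the domain of $L$. On $\ker(L+\mu)$ we integrate in $\tau$. On the orthogonal complement we apply $-\sum_{i\ge0}(L+\mu)^{-i-1}\partial_\tau^i$, which is a finite sum on polynomials. Since $(L+\mu)U_j=(j+1)U_{j+1}-h_j$, descending induction shows that each $U_j$ is smooth with polynomial growth.

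Thus $U=(-s)^{\omega/2}\sum_j\tau^jU_j(y)$ solves $\mc DU=h$ for $s<0$, and a power of $\mc E-\omega$ annihilates it. It remains to show that $U$ is smooth up to $s=0$ for $x\ne0$.

On $\{1\le|x|\le4\}\times[-1,0)$ we have $|U|\le C(-s)^{-\nu}$ for some $\nu>0$. By \eqref{eq:kato}, $(\partial_s-\Delta-C_1)(|U|+1)\le0$ there for some $C_1$. Put
\[
\eta=(|x|^2-1)(16-|x|^2),\qquad \psi=(\theta\eta^2-s)^{-\nu}.
\]
For small $\theta>0$,
\[
(\partial_s-\Delta)\psi\ge\nu(\theta\eta^2-s)^{-\nu-1}(1-C\theta)\ge0 .
\]
On the lateral boundary $\psi=(-s)^{-\nu}$. The maximum principle gives $|U|+1\le Ce^{C_1s}\psi$, so $U$ is bounded for $2\le|x|\le3$. The coefficients of $\mc D$ and the function $h$ are smooth up to $s=0$. By \eqref{eq:A1} and \eqref{eq:A2}, so is $U$ for $2<|x|<3$.

Finally, each parabolic dilate of $U$ is a finite linear combination of the functions $(\mc E-\omega)^jU$. Hence $U$ is smooth on $H$. The same argument with $h=0$ proves the statement on eigenfunctions.
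\end{proof}

\subsection{Expansion near a singular point}
Put
\[
\rho=(|x|^2+T(z)-t)^{1/2},\qquad A^0(X,t)=\bV(x,t-T(z)).
\]
We work on $\Omega=(\bar B\times[-t_1,0])\setminus\{(0,0)\}$, where the coordinate ball $B$ and the time $t_1>0$ are so small that $\rho\le1$. On $\Omega$ we have $|X|\le C\rho^\alpha$.

Let $\mc S^\mu$ be the space of smooth real functions $\varphi(X)$ on $\bar B$ such that
\[
|\partial^\beta\varphi|\le C_\beta\,\rho^{\mu-(1-\alpha)|\beta|}\quad\text{on }\Omega\text{ for all }\beta .
\]
Then $\mc S^\mu\mc S^{\mu'}\subset\mc S^{\mu+\mu'}$ and $\partial_i\mc S^\mu\subset\mc S^{\mu-1+\alpha}$. Every smooth function is in $\mc S^0$, and it is in $\mc S^\alpha$ if it vanishes at the origin. We claim that
\begin{equation}\label{eq:T}
\partial_iT\in\mc S^{1+\alpha}.
\end{equation}
Indeed, $T$ vanishes to order four. So $|\nabla T(z)|\le C_1|z|^3$, and $|\nabla^2T|\le C_1|z|^2$ on the ball of radius $|z|$ about $z$. Taylor's formula at $z'=z-\nabla T(z)/(C_1|z|^2)$, together with $T(z')\ge0$, gives $|\nabla T|^2\le2C_1|z|^2T$. Hence $|\nabla T|\le C\rho^{1+\alpha}$ and $|\nabla^2T|\le C\rho^{2\alpha}$. The remaining bounds in \eqref{eq:T} are trivial because $3\alpha\le1$.

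Let $\mc A^\omega$ be the space of finite sums of functions
\[
\varphi(X)\,U(x,t-T(z)),\qquad\varphi\in\mc S^\mu,\quad U\in\mc H^{\omega'},\quad\mu+\omega'\ge\omega .
\]
We abbreviate such a function by $\varphi U$. Orders add under products, and $\partial_t(\varphi U)=\varphi\,\partial_sU$. If $\partial_{x^i}U$ is read as $0$ for $i>m$, then \eqref{eq:T} gives
\begin{equation}\label{eq:slow}
\partial_i(\varphi U)-\varphi\,\partial_{x^i}U=(\partial_i\varphi)U-\varphi\,(\partial_iT)\,\partial_sU\in\mc A^{\omega-1+\alpha}.
\end{equation}
In particular $\partial^\beta\mc A^\omega\subset\mc A^{\omega-|\beta|}$. Therefore
\begin{equation}\label{eq:size}
|\partial^\beta f|\le C_\beta\,\rho^{\omega-\alpha/2-|\beta|}\qquad(f\in\mc A^\omega),
\end{equation}
where the loss $\alpha/2$ absorbs the logarithms. Since $\bV$ is homogeneous without logarithms, \eqref{eq:slow} and \eqref{eq:size} also give $|\partial^\beta A^0|\le C_\beta\rho^{-1-|\beta|}$.

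\begin{proposition}\label{prop:formal}
For every integer $j\ge0$ there is a pair $(A^j,a^j)$ on $\Omega$ with
\[
A^j-A^0\in\mc A^{-1+\alpha},\qquad a^j\in\mc A^{-2+\alpha},\qquad\mc R(A^j,a^j)\in\mc A^{-3+(j+1)\alpha}.
\]
\end{proposition}

\begin{proof}
We have $g^{il}-\delta^{il}\in\mc S^\alpha$. The Christoffel symbols, their derivatives and the Ricci tensor are in $\mc S^0$. Consider a term in $\mc R$ or $\mc P$. By \eqref{eq:slow}, up to an error whose order is higher by $\alpha$, we may replace $g$ by the flat metric and let spatial derivatives act only on the first argument of the factors from $\mc H$.

For the pair $(A^0,0)$, these replacements leave $\partial_s\bV+D_{\bV}^*F_{\bV}=0$. This proves the case $j=0$.

Suppose that $(A^j,a^j)$ has been found, and put $\omega=-1+(j+1)\alpha$. Write $\mc R(A^j,a^j)=\sum_i\varphi_ih_i$ as an element of $\mc A^{\omega-2}$. Use Lemma \ref{lem:onto} to solve $\mc DU_i=-h_i$, and set $u=\sum_i\varphi_iU_i\in\mc A^\omega$. Terms of $\mc P_{A^j,a^j}u$ that contain $A^j-A^0$ or $a^j$ also gain the order $\alpha$. Hence
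\[
\mc P_{A^j,a^j}u+\mc R(A^j,a^j)=\mc P_{A^j,a^j}u-\sum_i\varphi_i\,\mc DU_i\in\mc A^{\omega-2+\alpha}.
\]
Since $\omega\ge-1+\alpha$, we have $\mc N_{A^j}(u)\in\mc A^{2\omega-1}\subset\mc A^{\omega-2+\alpha}$ and $D_{A^j}^*u\in\mc A^{-2+\alpha}$. By \eqref{eq:expand}, the pair $(A^j+u,\,a^j-D_{A^j}^*u)$ has the required properties.
\end{proof}

\subsection{Approximate solutions on the manifold}
Fix a function $r:M\to[0,1]$ with $r^2$ smooth, $r=|X|$ near each $p_\ell$, and $r>0$ elsewhere. On $\RR^n$ we require $r=1$ outside a compact set. For $0<\theta\le1$ and $-1\le t\le0$, define
\[
d=(r^2-t)^{1/2},\qquad d_\theta=(\theta r^q-t)^{1/2}.
\]
Then $d_\theta\le d_1\le d$. Near $p_\ell$ we have $c\,d_1\le\rho\le Cd$. Coordinate derivatives refer to a fixed finite trivializing atlas that contains the chosen charts.

\begin{proposition}\label{prop:approx}
There is a constant $\Lambda$ with the following property. For every $N\ge0$ and every small $r_0>0$, there is a smooth pair $(\hat A,\hat a)$ on $(M\times[-t_1,0])\setminus\{(p_\ell,0)\}_\ell$, equal to $(A_*,0)$ outside the balls $B_{r_0}(p_\ell)$, such that $\hat{\mc R}=\mc R(\hat A,\hat a)$ and $(\hat A,\hat a)$ satisfy
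\begin{gather}
|\partial^\beta\hat A|\le C_\beta d_1^{-1-|\beta|},\qquad|\partial^\beta\hat a|\le C_\beta d_1^{-2-|\beta|},\qquad|\partial^\beta\hat{\mc R}|\le C_\beta d^Nd_1^{-|\beta|},\label{eq:H1}\\
|F_{\hat A}|\le\Lambda d_1^{-2}+C .\label{eq:H2}
\end{gather}
Near $p_\ell$,
\begin{equation}\label{eq:H3}
\begin{gathered}
|\partial^\beta(\hat A-A^0)|+\rho\,|\partial^\beta\hat a|\le C_\beta\rho^{-1+\alpha/2-|\beta|},\\
F_{\hat A}=F_{\bV_\ell}(x,t-T_\ell(z))+O(\rho^{-2+\alpha/2}).
\end{gathered}
\end{equation}
The constants other than $\Lambda$ may depend on $N$ and $r_0$. For fixed $N$, we have $\sup_t\|\hat A(t)-A_*\|_{W^{1,2}}\to0$ as $r_0\to0$.
\end{proposition}

\begin{proof}
Choose $j$ with $-3+(j+1)\alpha\ge N+1$. Near each $p_\ell$ put
\[
(\hat A,\hat a)=\big(\eta A^j+(1-\eta)A_*,\ \eta a^j\big),
\]
where $\eta$ is a standard cutoff that is supported in $B_{r_0}$ and equals $1$ on $B_{r_0/2}$. Then \eqref{eq:H1} and \eqref{eq:H3} follow from \eqref{eq:slow} and \eqref{eq:size}.

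We have $|F_{\bV_\ell}|(x,t-T_\ell)\le C_\ell\rho^{-2}$, with $C_\ell$ independent of $N$ and $r_0$. The error in \eqref{eq:H3} is at most $\rho^{-2}+C$. This gives \eqref{eq:H2}.

Finally, $|\hat A-A_*|+|\nabla_X(\hat A-A_*)|\le C|x|^{-2}$ on $B_{r_0}$, uniformly in $r_0$. The function $|x|^{-2}$ is locally square integrable because $m_\ell\ge5$ by Lemma \ref{lem:reduction}.
\end{proof}

\section{Estimates for the de-Turck flow}\label{sec:estimates}

\subsection{Functional spaces}
Let $W_\ell=V_\ell\times\RR^{k_\ell}$, let $L_\ell$ be its linearized operator, and put $\kappa=4\max_\ell\sup|F_{W_\ell}|$. Fix
\[
K>\max\{8\Lambda+6,\ 2\kappa+3\}.
\]
Then fix $\lambda>0$, not an eigenvalue of any $-L_\ell$, such that
\[
\delta_0:=2\lambda-\tfrac12(K+1)(q-2)>0 .
\]
If $q=2$, we take $\lambda$ below all positive eigenvalues. Next fix $N\ge2\lambda$ and a pair $(\hat A,\hat a)$ from Proposition \ref{prop:approx}. This order of choices is possible because $\Lambda$ does not depend on $N$. Write $\mc P=\mc P_{\hat A,\hat a}$, $\mc N=\mc N_{\hat A}$ and $\nabla=\nabla_{\hat A}$.

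Our weight is
\[
w=d^{\,\nu}d_\theta^{-K},\qquad\nu=2\lambda-1+K ,
\]
where $\theta$ will be chosen small. For forms on $M\times[-t_0,0)$, with $u$, $\nabla u$ and $f$ continuous, and for $C^2$ forms $v$ on $M$, define
\[
\|u\|_*=\sup\frac{|u|+d_\theta|\nabla u|}{w},\qquad\|f\|_{**}=\sup\frac{d_\theta^2|f|}{w},\qquad\|v\|_{\rm in}=\sup_{t=-t_0}\sum_{j\le2}\frac{d_\theta^j|\nabla^jv|}{w}.
\]
For fixed $\theta$ and $t_0$, the last norm is equivalent to the $C^2$ norm. Solutions of linear equations are understood in $W^{2,1}_{p,\rm loc}$ for all $p<\infty$.

Consider a backward parabolic cylinder of radius $c\,d_\theta$, with $c$ small and independent of $\theta$. On it the functions $d$, $d_\theta$ and $w$ are comparable to their values at the centre. By \eqref{eq:H1}, the coefficients of $\mc P$ rescaled to the unit cylinder have bounded derivatives of all orders. Hence \eqref{eq:A1} gives
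\begin{equation}\label{eq:local}
\|u\|_*\le C\big(\sup|u|/w+\|\mc Pu\|_{**}+\|u(-t_0)\|_{\rm in}\big),
\end{equation}
together with the corresponding scale-invariant H\"older bound for $u$. The constant is independent of $\theta$ and $t_0$.

\subsection{Linear estimates}
Put $\Phi=4|F_{\hat A}|+|\operatorname{Ric}|$.

\begin{lemma}\label{lem:barrier}
There is $\Gamma>0$ such that, for all sufficiently small $\theta$ and $t_0$,
\[
(\partial_t-\Delta-\Phi)w\ge(2d_\theta^{-2}-\Gamma d^{-2})\,w\quad\text{on }M\times[-t_0,0).
\]
\end{lemma}

\begin{proof}
We have $\partial_t\log w=\frac K2d_\theta^{-2}-\frac\nu2d^{-2}$. Also
\[
|\nabla d^2|^2\le Cd^2,\qquad|\Delta d^2|\le C,\qquad|\nabla d_\theta^2|^2\le C\theta d_\theta^2,\qquad|\Delta d_\theta^2|\le C\theta .
\]
Therefore $|\Delta w|\le C(d^{-2}+\theta d_\theta^{-2})w$. By \eqref{eq:H2} and $d_\theta^2\le\theta+t_0$, we have $\Phi\le(4\Lambda+C(\theta+t_0))d_\theta^{-2}$. The lemma follows because $K/2-4\Lambda>3$.
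\end{proof}

\begin{proposition}\label{prop:linear}
There are $\theta,R,C>0$ such that the following holds for all small $t_0$. There is a space $Z$ of smooth forms supported in $\bigcup_\ell B_{2R\sqrt{t_0}}(p_\ell)$, with $\dim Z\le\sum_\ell\operatorname{rank}\Pi_{<\lambda}(-L_\ell)$, and a linear map $(v,f)\mapsto u=\mc G(v,f)$, such that
\[
\mc Pu=f,\qquad u(-t_0)-v\in Z,\qquad\|u\|_*\le C(\|v\|_{\rm in}+\|f\|_{**}).
\]
\end{proposition}

\begin{proof}
We first construct an approximate inverse. Assume that $\|v\|_{\rm in}+\|f\|_{**}\le1$.

\emph{Step 1: the damped equation.} Let $\psi$ solve
\[
(\mc P+\Gamma d^{-2})\psi=f,\qquad\psi(-t_0)=v .
\]
On $\RR^n$ we take the solution that is bounded on compact subintervals of $[-t_0,0)$. By \eqref{eq:kato}, Lemma \ref{lem:barrier} and the maximum principle, $|\psi|\le w$. Then \eqref{eq:local} gives $\|\psi\|_*\le C$ and a scale-invariant H\"older bound.

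\emph{Step 2: removing the damping.} Let $R\ge1$ and $\theta\le R^{-2}/4$. Take $t_0$ so small that $r=|X|$ on the region $|y|\le2R$ at each $p_\ell$, and that $r^2\ge R^2(-t)$ outside the regions $|y|\le R$. For $|y|\le2R$ we have
\begin{equation}\label{eq:innerw}
d^2=(-t)\jy^2,\qquad-t\le d_\theta^2\le-2t,\qquad2^{-K/2}\le\frac{\sqrt{-t}\,w}{e^{-\lambda\tau}\jy^\nu}\le1 .
\end{equation}
Let $\chi_\ell=\chi(|y|/R)$, where $0\le\chi\le1$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. The function
\[
h_\ell=(-t)^{3/2}\,\Gamma\chi_\ell\,d^{-2}\psi
\]
satisfies $|h_\ell|\le Ce^{-\lambda\tau}\jy^{\nu-2}$. Since $K>2\kappa+3$, we have $\nu-2>2(\lambda+\kappa)$. So Lemma \ref{lem:inner}, with $v=0$ and exponent $\nu-2$, gives a solution of $(\partial_\tau-L_\ell)\tilde\phi_\ell=h_\ell$ with
\begin{equation}\label{eq:phi}
|\tilde\phi_\ell|+\jy^{-1}|\nabla\tilde\phi_\ell|\le C_1e^{-\lambda\tau}\jy^{\nu-2}.
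\end{equation}
Here $C_1$ is independent of $R$, $\theta$ and $t_0$. The initial value of $\tilde\phi_\ell$ lies in $\operatorname{Ran}\Pi_{<\lambda}$ and has size $O(t_0^\lambda)$. By \eqref{eq:A2} and the H\"older bound for $\psi$, the spatial derivatives of $\tilde\phi_\ell$ up to order two are at most $C_Re^{-\lambda\tau}$ on $|y|\le2R$.

Put $\phi_\ell=(-t)^{-1/2}\tilde\phi_\ell$ and
\[
\mc G'(v,f)=\psi+\sum_\ell\chi_\ell\phi_\ell .
\]
Then $\|\mc G'(v,f)\|_*\le C_R$. The initial value of $\mc G'(v,f)$ lies in $v+Z$, where $Z$ is spanned by the forms $\chi_\ell\,\xi(X/\sqrt{t_0})$, with $\xi$ an eigenfunction of $-L_\ell$ of eigenvalue less than $\lambda$.

\emph{Step 3: the error.} Let $\mc P_\ell=\mc P_{\bW_\ell,0}$, formed with the flat metric. By \eqref{eq:similarity}, we have $\mc P\mc G'(v,f)=f+\mc K(v,f)$, where
\[
\mc K(v,f)=-\Big(1-\sum_\ell\chi_\ell^2\Big)\Gamma d^{-2}\psi+\sum_\ell[\mc P_\ell,\chi_\ell]\phi_\ell+\sum_\ell(\mc P-\mc P_\ell)(\chi_\ell\phi_\ell).
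\]
On the support of the first term, $d_\theta^2/d^2\le R^{-2}+\theta$. So its $\|\cdot\|_{**}$ norm is at most $2\Gamma R^{-2}$.

The second term is supported in $R\le|y|\le2R$, where
\[
|[\partial_\tau-L_\ell,\chi_\ell]\tilde\phi_\ell|\le C\big(|\tilde\phi_\ell|+R^{-1}|\nabla\tilde\phi_\ell|\big).
\]
By \eqref{eq:innerw} and \eqref{eq:phi}, its norm is at most $CC_1R^{-2}$.

For the third term, note that $T_\ell(\sqrt{-t}\,\cdot)/(-t)\to0$ in $C^\infty_{\rm loc}$ as $t\to0$. Together with \eqref{eq:H3}, this shows that in similarity variables the coefficients of $\mc P-\mc P_\ell$ tend to zero uniformly on $|y|\le2R$. This operator contains no time derivative. So the norm of the third term is at most $C_R\,o(1)$ as $t_0\to0$.

We choose $R$ large, then $\theta$ small, and then $t_0$ small. By linearity,
\[
\|\mc K(v,f)\|_{**}\le\tfrac12(\|v\|_{\rm in}+\|f\|_{**})\quad\text{for all }(v,f).
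\]
A Neumann series solves $f'+\mc K(v,f')=f$, and we set $\mc G(v,f)=\mc G'(v,f')$.
\end{proof}

From now on $\theta$ is fixed.

\subsection{Nonlinear estimates}
Since $d_\theta^2\ge c\,d^q$, our choice of $\lambda$ gives
\begin{equation}\label{eq:wsmall}
w/d_\theta=d^{2\lambda-2}(d/d_\theta)^{K+1}\le Cd^{\delta_0-2},\qquad\text{and hence}\qquad d_\theta w\le C .
\end{equation}

\begin{lemma}\label{lem:nonlinear}
\begin{enumerate}[label=(\alph*)]
\item If $\|u\|_*,\|u'\|_*\le1$, then
\[
\|\mc N(u)-\mc N(u')\|_{**}\le C(\|u\|_*+\|u'\|_*)\|u-u'\|_* ,
\]
with $C$ independent of $t_0$.
\item For every $\varepsilon>0$ and all sufficiently small $t_0$, there is a smooth $u_0$ with $u_0(-t_0)=0$ and $\|u_0\|_*+\|\mc Pu_0+\hat{\mc R}\|_{**}\le\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The quadratic terms of $\mc N$ have size $w^2/d_\theta$ and the cubic term has size $w^3$. By \eqref{eq:wsmall}, both are at most $Cw/d_\theta^2$.

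(b) Since $w\ge d^{2\lambda-1}$ and $N\ge2\lambda$, \eqref{eq:H1} gives $d_\theta^2|\hat{\mc R}|/w\le Cd^3$. Let $0\le\eta\le1$ be a smooth function on $M$ that vanishes near the $p_\ell$ and equals $1$ where $r\ge r_1$. Put
\[
u_0=-(t+t_0)\,\eta\,\hat{\mc R}(\cdot,0).
\]
Over the support of $\eta$, all coefficients are smooth up to $t=0$, and $w$ and $d_\theta$ are bounded above and below. Hence $u_0$ and $\mc Pu_0+\eta\hat{\mc R}$ have norms at most $C(r_1)t_0$. Also $\|(1-\eta)\hat{\mc R}\|_{**}\le C(r_1^2+t_0)^{3/2}$. Choose $r_1$ small and then $t_0$ small.
\end{proof}

\section{Main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: existence.} By Proposition \ref{prop:linear} and Lemma \ref{lem:nonlinear}, there is $\varepsilon_1\in(0,1)$, independent of $t_0$, with the following property. If $t_0$ and $\|v\|_{\rm in}$ are small, then
\[
u\longmapsto u_0+\mc G\big(v,\ \mc N(u)-\hat{\mc R}-\mc Pu_0\big)
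\]
is a contraction of the ball $\|u\|_*\le\varepsilon_1$. Its fixed point depends on $v$ in a Lipschitz way and satisfies
\begin{equation}\label{eq:fixed}
\mc Pu=\mc N(u)-\hat{\mc R},\qquad u(-t_0)=v+\zeta_0(v),
\end{equation}
where $\zeta_0$ is a Lipschitz map with values in $Z$. If $v$ is smooth, then $u$ is smooth on $M\times[-t_0,0)$ by parabolic regularity.

Put $B=\hat A+u$ and $b=\hat a-D_{\hat A}^*u$. By \eqref{eq:expand}, $\mc R(B,b)=0$. So \eqref{eq:gauge} defines a solution $A$ of \eqref{eq:YM} with
\[
A(-t_0)=\hat A(-t_0)+v+\zeta_0(v).
\]
We show that all these solutions satisfy (a)--(c). Constants in Steps 2 and 3 may depend on the solution.

\emph{Step 2: curvature.} Let $t\ge-t_0/2$. Rescale \eqref{eq:fixed} on a cylinder of radius $c\,d_\theta$ contained in $M\times[-t_0,0)$, and divide $u$ by the value of $w$ at the centre. The quadratic and cubic terms acquire the factors $d_\theta w$ and $(d_\theta w)^2$, which are bounded. By \eqref{eq:H1}, the rescaled source is bounded with all derivatives. Applying \eqref{eq:A1}, and then \eqref{eq:A2} repeatedly, gives
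\begin{equation}\label{eq:higher}
|\partial^\beta u|\le C_\beta\,w\,d_\theta^{-|\beta|}\le C_\beta\,d^{\delta-2}d_\theta^{1-|\beta|},\qquad\delta=\min\{\delta_0,\alpha/2\}<1 .
\end{equation}
Hence $B$, $b$, $S$ and $A$ extend smoothly to $t=0$ away from the $p_\ell$.

Near $p_\ell$ we have $\rho\le Cd$. So \eqref{eq:higher} gives $|u|\le C\rho^{\delta-1}$ and $|\nabla_Xu|\le C\rho^{\delta-2}$. Since $|\hat A|\le C/\rho$, \eqref{eq:H3} yields
\[
F_B=F_{\bV_\ell}(x,t-T_\ell(z))+O(\rho^{\delta-2}).
\]
Now $|F_A|=|F_B|$, and the metric is Euclidean up to $O(\rho^\alpha)$. This proves (c). As $\rho^2\ge-t$ and $V_\ell$ is nonflat, (a) follows.

\emph{Step 3: convergence in a fixed gauge.} Fix $R'>0$. Near $(p_\ell,0)$, on the region $|X|\le R'\sqrt{-t}$, the functions $\rho$, $d$ and $d_\theta$ are comparable to $\sqrt{-t}$. By \eqref{eq:H3} and \eqref{eq:higher},
\[
\sqrt{-t}\,B(\sqrt{-t}\,y,t)=W_\ell(y)+O((-t)^{\delta/2})\quad\text{in }C^\infty_{\rm loc},
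\]
and on this region $|\partial^\beta b|\le C_\beta(-t)^{(\delta-2-|\beta|)/2}$.

If $(X,t)$ lies in the region, so does $(X,t')$ for every earlier time $t'$. We may therefore integrate the equation $\partial_tS=Sb$ and its spatial derivatives from the initial time. First, $S(p_\ell,t)=S_\ell+O((-t)^{\delta/2})$ for some $S_\ell\in G$. Next, $b$ is skew-symmetric, so for spatial $\beta\ne0$,
\[
\partial_t|\partial^\beta S|\le C\sum_{\beta'<\beta}|\partial^{\beta'}S|\,|\partial^{\beta-\beta'}b| .
\]
Since $\delta<1$, induction gives $|\partial^\beta S|\le C_\beta(-t)^{(\delta-|\beta|)/2}$ on the region. Thus $S(\sqrt{-t}\,y,t)=S_\ell+O((-t)^{\delta/2})$ in $C^\infty_{\rm loc}$. By \eqref{eq:gauge}, the rescaled connection $A$ converges at this rate to $S_\ell W_\ell S_\ell^{-1}$. This is (b).

\emph{Step 4: the initial data.} Take for $A$ the solution with $v=0$, and put $\zeta=\zeta_0-\zeta_0(0)$. This proves (d). If all $k_\ell=0$, then $q=2$, and our choice of $\lambda$ gives $\operatorname{rank}\Pi_{<\lambda}(-L_\ell)=I(V_\ell)$.

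For (e), choose $r_0<\eta_0$ in Proposition \ref{prop:approx} so small that $\|\hat A(t)-A_*\|_{W^{1,2}}<\eta_0/2$. This does not affect $\lambda$, $N$ or $\delta$. The form $\zeta_0(0)=u(-t_0)$ is supported in balls of radius $2R\sqrt{t_0}$. By $\|u\|_*\le1$ and \eqref{eq:wsmall}, it and its first derivatives are at most $C/t_0$, with $C$ independent of $t_0$. So its squared $W^{1,2}$ norm is at most $Ct_0^{n/2-2}$, which tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euclid}]
Take $M=\RR^n$, $p_1=0$, $q=2$ and $(\hat A,\hat a)=(\bW,0)$, so that $\hat{\mc R}=0$. Choose $r$ with $c\min\{1,|X|\}\le r\le|X|$. By Lemma \ref{lem:conical}, the estimates \eqref{eq:H1}--\eqref{eq:H3} hold. Define $w$ with the given $\lambda$.

Fix $R$ large, and then $\theta$ and $t_0$ small, so that Lemma \ref{lem:barrier} and \eqref{eq:innerw} hold, and so that $\Gamma d_\theta^2/d^2\le1$ for $|y|\ge R$. By scaling, it suffices to construct the flow on $[-t_0,0)$. Constants may now depend on $t_0$.

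Let $\|v\|_{\rm in}+\|f\|_{**}\le1$. Since $\sqrt{-t}\,w\le e^{-\lambda\tau}\jy^\nu$ and $d_\theta^2\ge-t$ everywhere, Lemma \ref{lem:inner} applies. It gives a solution of $\mc Pu=f$ with polynomial growth, such that $|u|\le Cw$ for $|y|\le R$. In similarity variables, $u(-t_0)-v$ is a combination of eigenfunctions with nonpositive eigenvalues, with bounded coefficients. By Lemma \ref{lem:onto}, these eigenfunctions are bounded with all derivatives. Hence $\|u(-t_0)\|_{\rm in}\le C$.

For $|y|\ge R$, Lemma \ref{lem:barrier} gives $(\partial_t-\Delta-\Phi)w\ge d_\theta^{-2}w$. By \eqref{eq:kato} and the maximum principle for functions of polynomial growth, $|u|\le Cw$ there as well. Then \eqref{eq:local} gives $\|u\|_*\le C$.

We have thus obtained a bounded linear solution operator $\mc G$ for which $Z$ is the rescaled kernel of $\Pi_{>0}$. Steps 1--3 above apply with $u_0=0$, and the fixed point satisfies $\|u\|_*\le C\|v\|_{\rm in}$. Finally, $S^*A=B=\bW+u$, and $w$ is comparable to $d^{2\lambda-1}$ because $q=2$.
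\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:converse}]
(a) By Weinkove's theorem, each Type-I tangent flow is a nonflat soliton with bounded curvature. Conversely, such a soliton on $\RR^5$ is conical by Lemma \ref{lem:reduction}, because there is no nonflat one on $\RR^4$. So Theorem \ref{thm:main} realizes it.

(b) Weinkove's theorem shows that (i) implies (ii), and (iii) clearly implies (i). Assume (ii). Let $m\le n$ be the least dimension in which there is a nonflat $\g$-valued soliton $V$ with bounded curvature. By Lemma \ref{lem:reduction}, $V$ is conical. Theorem \ref{thm:main}, with $V_\ell=V$, $k_\ell=n-m$ and $T_\ell=|z|^4$, gives (iii). If $\g$ contains $\mathfrak{so}(5)$, then the product of Weinkove's soliton on $\RR^5$ with $\RR^{n-5}$ gives (ii).
\end{proof}

\appendix
\section{Local parabolic estimates}\label{app}
We recall the standard estimates used above; see \cite[Chapters IV and VII]{LSU68}. Let $Q_1\subset Q_2$ be backward parabolic cylinders of radii $1$ and $2$ with the same centre. Let a vector-valued function $u$ solve
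\[
\partial_tu-g^{ij}\partial_i\partial_ju+b^i\partial_iu+cu=f\quad\text{in }Q_2 .
\]
Here the $g^{ij}$ are scalar and uniformly elliptic, the $b^i$ and $c$ are matrices, and all coefficients are smooth. Write $C^\mu$ for the parabolic H\"older spaces. The $W^{2,1}_p$ estimate for large $p$ and the Schauder estimate give
\begin{align}
\|u\|_{C^{3/2}(Q_1)}&\le C\big(\|u\|_{L^\infty(Q_2)}+\|f\|_{L^\infty(Q_2)}\big),\label{eq:A1}\\
\|u\|_{C^{j+5/2}(Q_1)}&\le C_j\big(\|u\|_{L^\infty(Q_2)}+\|f\|_{C^{j+1/2}(Q_2)}\big),\qquad j\ge0 .\label{eq:A2}
\end{align}
The constants depend only on the dimensions, the ellipticity, and bounds for the coefficients and their derivatives. Both estimates remain true on the cylinders intersected with $\{t\ge t_*\}$, provided that $\|u(t_*)\|_{C^2}$ is added to the right side of \eqref{eq:A1} and $\|u(t_*)\|_{C^{j+5/2}}$ to the right side of \eqref{eq:A2}. In \eqref{eq:A1} the constant is independent of $t_*$, as one sees by extending $u-u(t_*)$ by zero to earlier times.

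\end{document}
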